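# A short proof of the Yau–Zaslow formula in every index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee and Leung proved the Yau–Zaslow formula for classes of index two on a K3 surface. We give a short proof that works for every index. We degenerate the K3 surface along an elliptic curve, twist the curve class by a torsion point, and sum over the torsion points against a character. This sum isolates the multiple cover term. It also cancels every term of the degeneration formula except those of maximal tangency. What remains is a count of sublattices of $\mathbb Z^2$.

## 1. Introduction

Let $\beta\ne0$ be an effective class on a complex projective K3 surface. Its *index* is the largest integer dividing it. Let $N(\beta)$ be its reduced genus zero Gromov–Witten invariant. Define $G(n)$ for $n\in\mathbb Z$ by
$$\sum_n G(n)\,q^{n+1}=\prod_{j\ge1}(1-q^j)^{-24}.$$

**Theorem.** For every such $\beta$,
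$$N(\beta)=\sum_{k\mid\beta}\frac1{k^3}\,G\!\left(\frac{\beta^2}{2k^2}\right).$$

The family invariants $GW^{\mathcal H}_{A,0}$ of Lee and Leung are the same numbers (see §2). The cases of index one and two therefore give their main theorem.

**Corollary** ([LL, Theorem 1.1]). If $A/2$ and $B$ are primitive classes on a K3 surface and $A^2=B^2$, then
$$GW^{\mathcal H}_{A,0}-GW^{\mathcal H}_{B,0}=\tfrac18\,GW^{\mathcal H}_{A/2,0}.$$

### Earlier proofs

The formula was predicted by Yau and Zaslow [YZ]. The primitive case was treated by Beauville [Be] and Bryan–Leung [BL], and the case of index two and square $8$ by Gathmann [Ga]. The following proofs cover all classes of index two.

- Lee and Leung [LL] combine the genus one topological recursion relation with sum formulas in genera one and two. They need three sections of descendent computations on $\mathbb P^1\times E$, a parity statement in genus two, and an identity of quasimodular forms of level two.
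- Wu [Wu] computes Euler characteristics of moduli of sheaves on reducible and nonreduced curves. He uses results of Yoshioka, and nodality and transversality results of Chen.
- Klemm, Maulik, Pandharipande and Scheidegger [KMPS] first proved the Theorem in every index. They use Noether–Lefschetz theory, mirror symmetry for the STU model, and the Harvey–Moore identity.
- Pandharipande and Thomas [PT] prove a generalization to all genera through the Gromov–Witten/pairs correspondence.

More recently, Oberdieck and Pandharipande [OP] derived the multiple cover formula for all descendents from a conjectural Gromov–Witten/pairs correspondence in families.

### What is new

The statement is known, and the contribution is the proof. It uses one degeneration and only genera zero and one. It needs no modular form identity, mirror symmetry or moduli of sheaves, and it does not assume the primitive case.

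The new step is the cancellation in §5. After it, the relative invariants of the rational elliptic surfaces in the degeneration appear as a common factor that never has to be computed. The only nontrivial count left is a count of isogenies.

Several ingredients come from earlier work:

- Comparing topological recursion with a degeneration is the method of Ionel–Parker [IP], used in [Le2, LL]. Rim tori also come from their work.
- The degeneration to two rational elliptic surfaces is used for primitive classes in [MPT].
- Changing the index by a torsion twist was done for abelian surfaces by Blomme [Bl] and Blomme–Carocci [BC]. The numbers in §6 are simple instances of their correlated invariants. An extension to K3 surfaces, through toric and Looijenga pairs, is proposed in [BCU].
- Refining maximal tangency counts by the point of contact goes back to Takahashi; see [CGKT].

## 2. Standard tools

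**(T1) Reduced classes from families.** Let $X=X_{a_0}$ lie in a smooth one-parameter family of K3 surfaces with holomorphic symplectic forms $\Omega_a$. Suppose the period $\int_\beta\Omega_a$ has a simple zero at $a_0$ and no other zero. Then the fibrewise virtual class of the family in class $\beta$ is the reduced class $[\overline M_{g,n}(X,\beta)]^{\rm red}$ ([MP2, §2.2], [KT, §2]).

For the twistor family this is the definition of Bryan and Leung [BL], and Lee's invariants $GW^{\mathcal H}$ agree with theirs [Le1]. As usual, we identify the algebraic and symplectic invariants ([LT]; compare the introduction of [KMPS]).

**(T2) Invariance and the initial value.** Let $\gamma$ be primitive with $\gamma^2=2n$, and take $\gamma$ effective if $n\ge-1$. Then $N(r\gamma)$ depends only on $r$ and $n$ [BL, MP2]. Call it $N(r,n)$.

If $n<-1$, then $N(r,n)=0$, since a generic deformation has no curve in this class. The Aspinwall–Morrison formula for covers of a rigid smooth rational curve [Vo] gives $N(r,-1)=r^{-3}$.

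**(T3) Topological recursion.** For a divisor class $F$ and $g=0,1$, put
$$\langle\tau_gF\rangle_{g,\beta}=\int_{[\overline M_{g,1}(X,\beta)]^{\rm red}}\psi^g\,\mathrm{ev}^*F .$$
Then
$$\langle\tau_0F\rangle_{0,\beta}=(F\cdot\beta)\,N(\beta),\qquad \langle\tau_1F\rangle_{1,\beta}=\frac{\beta^2}{24}\,(F\cdot\beta)\,N(\beta).\tag{1}$$

The first equation is the divisor equation. For the second, recall that in genus one $\psi$ is $\frac1{24}$ times the class of curves with two points glued, plus the divisor where the marked point lies on a rational tail. Apply the splitting formulas for reduced classes [MPT, §7]. The first term inserts the diagonal of $X$, which gives the factor $\beta^2$. In the second term the genus one part must be contracted, because ordinary virtual classes of $X$ vanish in nonzero degree. It then contributes $-c_1(X)/24=0$.

**(T4) The degeneration formula.** Let $\mathcal X\to U\times V$ be a projective algebraic family of surfaces, restricted to a product of discs with coordinates $(a,s)$. Assume that it is smooth over $s\neq0$. Assume that over $s=0$ it is a union $W\cup_DW'$, with local equation $z_1z_2=s$ along $D$. Here $W,W',D$ are smooth over $U$ and need not be connected.

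Stable maps to the fibres (expanded when $s=0$) of a fixed class in $H_2(\mathcal X)$ form a stack proper over $U\times V$. Its fibrewise virtual class commutes with base change. The restriction of this class to $s=0$ is
$$\sum_\eta c_\eta\;\mathrm{gl}_*\,\Delta^!\,[M_\eta\times_UM'_\eta]^{\rm vir}.\tag{2}$$
Here $\eta$ runs over the splittings of the discrete data. The spaces $M_\eta$ and $M'_\eta$ parametrize relative maps, with possibly disconnected domains, to the fibres of $(W,D)$ and $(W',D)$. The diagonal $\Delta$, taken over $U$, matches their contact points, and $\mathrm{gl}$ glues them. The coefficient $c_\eta$ is the product of the contact orders divided by $|\mathrm{Aut}\,\eta|$.

This is Jun Li's formula [Li, Theorem 3.15]. See also [AF] and [KLR, Theorem 1.5], and [AMW] for the equivalence of these versions.

*The parameter $a$.* Those references take $U$ to be a point. Like [LL], we use the formula with a parameter, and the proof is the same for the following reason. Regard $\mathcal X\to V$ as a degeneration of threefolds. A connected curve of vertical class lies in a single fibre over $U$, so the moduli stacks and gluing maps are the usual ones. Only the obstruction theory changes. In the setting of [KLR] it becomes $(R\pi_*f^*\Theta)^\vee$ relative to $\mathfrak M\times U$, where $\Theta$ is the vertical log tangent bundle and $\mathfrak M$ is a stack of log curves independent of the target.

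The obstruction theory is used twice. First, the decomposition of $[\mathfrak M_{s=0}]$ by splittings is pulled back virtually. This works for any relative perfect obstruction theory [Ma]. Second, a glued curve is compared with its pieces $f_v$ by the normalization sequence
$$0\to f^*\Theta\to\bigoplus_v f_v^*\Theta\to\bigoplus_{\text{gluing nodes }P}\Theta_{f(P)}\to0 .$$
Taking $\Theta$ vertical replaces the quotient $T_D$ of $\Theta|_D$ by $T_{D/U}$. This is the normal bundle of the diagonal over $U$, as (2) requires.

## 3. Reduction to a recursion

Define numbers $D_r(n)$, by induction on $r$, through
$$N(r,n)=\sum_{k\mid r}D_k(r^2n/k^2).\tag{3}$$
In other words, $N(\beta)=\sum_{k\mid\beta}D_k(\beta^2/2k^2)$. For example, $D_2(n)=N(2,n)-N(1,4n)$ is the left side of the Corollary.

If $n\le-1$ and $k<r$, the argument $r^2n/k^2$ is less than $-1$. So (T2) and induction give
$$D_r(n)=0\quad(n<-1),\qquad D_r(-1)=r^{-3}.\tag{4}$$

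Fix $m\ge1$, and let $\sigma(j)$ be the sum of the divisors of $j$. We will prove
$$(n+1)\,D_m(n)=24\sum_{j\ge1}\sigma(j)\,D_m(n-j).\tag{5}$$
Logarithmic differentiation shows that $G$ satisfies the same recursion. Thus (4) and (5) give $D_m=m^{-3}G$, which is the Theorem.

Let
$$E=\{y^2=x^3+1\}\cong\mathbb C/\Lambda,\qquad\Lambda=\mathbb Z[e^{2\pi i/3}],$$
and let $\xi$ be the coordinate on $\mathbb C$. Fix a character $\chi$ of the torsion group $E[m]$ of order exactly $m$. For a function $\phi$ on $E[m]$ put
$$\widehat\phi=\sum_{t\in E[m]}\chi(t)\,\phi(t).$$
We use the following observation twice.

> $(*)$ Let $k$ be a divisor of $m$ with $k<m$. If $\phi$ is invariant under translation by $E[m/k]$, then $\widehat\phi=0$.

Indeed, $E[m/k]=kE[m]$, and $\chi$ is nontrivial on this subgroup because $\chi^k\ne1$.

## 4. A curve class for each torsion point

**Lemma 1.** There is a rational elliptic surface $R\to\mathbb P^1_u$, with zero section $O$, which is identified with $(\text{disc})\times E$ near $u=0$ and has the following property. For each $t\in E[m]$ there is a section $S$ given near $u=0$ by $\xi=\rho(u)$, where $\rho(0)\equiv t \bmod\Lambda$ and $\rho'(0)\ne0$.

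*Proof.* Let $(x(u),y(u))$ be a linear parametrization of the tangent line to $E$ at the point $\xi=1/(2m)$, with tangency at $u=0$. Then $b(u)=y(u)^2-x(u)^3$ has degree $2$ or $3$, and $b\equiv1 \bmod u^2$. Let $R$ be the relatively minimal smooth model of $y^2=x^3+b(u)$. It is a rational elliptic surface, trivialized near $u=0$ by $(x,y)\mapsto(b^{-1/3}x,\,b^{-1/2}y)$.

In this trivialization the section $(x(u),y(u))$ has value $1/(2m)$ and nonzero derivative at $0$. The ring $\Lambda$ acts on sections by complex multiplication. Write $t=\lambda/m$ with $0\ne\lambda\in\Lambda$, and multiply this section by $2\lambda$. ∎

Fix $t$, $S$ and $\rho$, and put $\lambda=m\rho(0)\in\Lambda$. We write $F$ for the fibre class on every surface below.

For small $a$ and small $s\ne0$, let $X_{a,s}$ be the pullback of $R$ under
$$z\longmapsto u=a+z+s^2/z .$$
This is a double cover of $R$ branched along the two smooth fibres $u=a\pm2s$, so it is a K3 surface.

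To extend the family to $s=0$, take the surface $\{zw=s^2\}\subset\mathbb P^1\times\mathbb P^1\times\mathbb A^1$, blow up its singular point, and pull back $R$ by $u=a+z+w$. This gives a family $\mathcal X\to U\times V$ as in (T4), with
$$X_{a,0}=R\ \cup_E\ (\mathbb P^1\times E)\ \cup_E\ R .$$
Both copies of $R$ are glued along the fibre $u=a$. We call the $w$-component the left one and the $z$-component the right one. For $U$ and $V$ small, $\mathcal X$ retracts onto $X_{0,0}$. Let $\mathrm{sp}\colon H_2(X_{a,s},\mathbb Z)\to H_2(X_{0,0},\mathbb Z)$ be the induced map.

Fix a small circle $|z|=\epsilon$, with $|a|,|s|\ll\epsilon$. We define two kinds of cycles on $X_{a,s}$.

- For $\nu\in\Lambda=H_1(E)$, the *rim torus* $T_\nu$ is the product of this circle with a loop of class $\nu$.
- The cycle $\Sigma$ is the pullback of $O$ over $|z|\le\epsilon$ and the pullback of $S$ over $|z|\ge\epsilon$, joined over the circle by the segments from $0$ to $\rho(u)$.

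For $d\in\mathbb Z$ put
$$\beta=\beta_{t,d}=m\Sigma+dF-T_\lambda .$$

**Lemma 2.** For $U$ and $V$ small enough, the following hold.

1. A curve in $X_{a,0}$ has class $\mathrm{sp}(\beta)$ exactly when its three parts have classes $mO+d_1F$, $\ m[\mathbb P^1]+eF$ and $mS+d_2F$, with $d_1+e+d_2=d$.
2. We have $\beta\cdot F=m$ and $\beta^2=2m(d-m)$. An integer $k\ge1$ divides $\beta$ exactly when $k\mid m$, $k\mid d$ and $t\in E[m/k]$.
3. For $s\neq0$, the period of $\beta$ has a single zero $a(s)\in U$. This zero is simple, and $a(s)\to0$ as $s\to0$. Every other class with the same image under $\mathrm{sp}$ has nowhere vanishing period.

*Proof.* (1) By Mayer–Vietoris, $H_2(X_{0,0})$ is torsion free, and the only relations among classes from the three components identify their fibre classes. Also $\mathrm{sp}(\Sigma)=O+[\mathbb P^1]+S$ and $\mathrm{sp}(T_\nu)=0$. This proves (1).

The map $X_{a,s}\to X_{0,0}$ collapses two necks $S^1\times E$ onto $E$ and is a homeomorphism elsewhere. By excision, a class in $\ker(\mathrm{sp})$ comes from the necks, so it has the form $jF+T_\nu$. Since $\mathrm{sp}(F)\ne0$,
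$$\ker(\mathrm{sp})=\{T_\nu:\nu\in\Lambda\}.$$
This subgroup is saturated, because the target of $\mathrm{sp}$ is torsion free.

(3) The symplectic form is $\Omega=\frac{dz}z\wedge\frac{dx}y$. Near the circle it is a constant multiple of $b(u)^{-1/6}\frac{dz}z\wedge d\xi$. It vanishes on the holomorphic parts of $\Sigma$. After rescaling $\Omega$ and orienting the tori suitably, we get
$$\int_{T_\nu}\Omega=\nu,\qquad \int_\Sigma\Omega=\varpi(a,s):=\frac{\oint\rho(u)\,b(u)^{-1/6}\,dz/z}{\oint b(u)^{-1/6}\,dz/z}.$$
The function $\varpi$ is holomorphic near $(0,0)$, and $\varpi(a,0)=\rho(a)$ by Cauchy's formula.

The period of $\beta+T_\nu$ is therefore $m\varpi(a,s)-\lambda+\nu$. The function $m\varpi-\lambda$ vanishes at the origin, and its $a$-derivative there is $m\rho'(0)\ne0$. Since $\Lambda$ is discrete, (3) follows from the implicit function theorem.

(2) The cycle $\Sigma$ is homologous to a $C^\infty$ section, whose normal bundle is the vertical tangent bundle. Since $c_1(X_{a,s})=0$, this gives $\Sigma^2=-2$. Clearly $\Sigma\cdot F=1$. Rim tori can be moved off $\Sigma$, off $F$ and off each other. This gives $\beta\cdot F$ and $\beta^2$.

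If $k\mid\beta$, then $k$ divides $\beta\cdot F=m$ and $\beta\cdot\Sigma=d-2m$, and hence divides $T_\lambda$. The rim tori form a saturated subgroup, and their periods identify it with $\Lambda$. So $\lambda\in k\Lambda$, which means $(m/k)t=0$. The converse is clear. ∎

From now on we regard $\beta_{t,d}$ as an algebraic class on $X_{a(s),s}$. It has positive degree on the nef class $F$. By Riemann–Roch, its primitive part is therefore effective whenever it has square at least $-2$. So (3) applies, and Lemma 2 gives
$$N(\beta_{t,d})=\sum_{k\mid\gcd(m,d)}D_k\!\left(\frac{m(d-m)}{k^2}\right)\mathbf 1_{E[m/k]}(t).$$
By $(*)$, only the term $k=m$ survives summation against $\chi$.

Put $I_{g,d}(t)=\langle\tau_gF\rangle_{g,\beta_{t,d}}$. For $d=m(n+1)$ we have $\beta^2=2m^2n$, so (1) gives
$$\widehat I_{0,\,m(n+1)}=m\,D_m(n),\qquad \widehat I_{1,\,m(n+1)}=\frac{m^2n}{12}\cdot m\,D_m(n).\tag{6}$$

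## 5. Only maximal tangency survives

We compute $I_{g,d}(t)$ by (T4), with $W$ the two outer components and $W'$ the middle one. Represent $F$ by the fibre over $z=w=s$. At $s=0$ this meets only the middle component, so the marked point lies there.

A splitting $\eta$ has contact orders $\mu=(\mu_1,\dots,\mu_\ell)$ on the left and $\mu'=(\mu'_1,\dots,\mu'_{\ell'})$ on the right. Both are partitions of $m$. The contact points map to a point $(\xi,\xi')\in E^\ell\times E^{\ell'}$. Consider the closed subgroups
$$K_\eta=\Big\{\sum\mu_i\xi_i=0=\sum\mu'_j\xi'_j\Big\}\ \subset\ L_\eta=\Big\{\sum\mu_i\xi_i=\sum\mu'_j\xi'_j\Big\}.$$
For $v\in E$, write $(0,v)$ for the point with all $\xi_i=0$ and all $\xi'_j=v$. Note that $(0,t)\in L_\eta$ for $t\in E[m]$.

**Lemma 3.** There are classes $A_\eta\in H_*(K_\eta,\mathbb Q)$ and $B_\eta\in H_*(L_\eta,\mathbb Q)$ such that
$$I_{g,d}(t)=\sum_\eta c_\eta\;B_\eta\cdot\big(A_\eta+(0,t)\big).\tag{7}$$
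Here $+$ denotes translation, and the intersection number is taken in $L_\eta$. The index set and the data $c_\eta,A_\eta,B_\eta$ are independent of $t$.

*Proof.* A curve in $\mathbb P^1\times E$ cuts linearly equivalent divisors on the two ends. By Abel's theorem, applied on each level of an expanded target, the contact points of a relative map to the middle component lie in $L_\eta$. The middle component does not depend on $a$. Let $B_\eta$ be the pushforward to $L_\eta$ of its virtual class capped with $\psi^g\,\mathrm{ev}^*F$.

On $R$, homological and linear equivalence agree. So, in the same way, a relative map of class $mO+d_1F$ satisfies $\sum\mu_i\xi_i=0$. Pairs of relative maps of classes $mO+d_1F$ and $mO+d_2F$, as $a$ varies, therefore push forward to a Borel–Moore class on $K_\eta\times U$. Since $U$ is a disc, this class is $A_\eta\times[U]$, where $A_\eta$ is the class for $a=0$.

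By Lemma 2(1), the class we need on the right is $mS+d_2F$. Translation by $S$ is an automorphism of $R$ which takes $mO+d_2F$ to this class, and it acts on the fibre $u=a$ by $\rho(a)$. We use it to identify the splittings for different $t$. The outer components then contribute the image of $A_\eta\times[U]$ under
$$\Phi\colon K_\eta\times U\to E^\ell\times E^{\ell'},\qquad \Phi(p,a)=p+(0,\rho(a)).$$

The equation of $L_\eta$ pulls back under $\Phi$ to the equation $m\rho(a)=0$ in $E$. For $U$ small, its only solution is $a=0$, and this solution is simple. Hence $\Phi$ is transverse to $L_\eta$, with preimage $K_\eta\times\{0\}$. The degree of the $\eta$-term of (2) is therefore the $\eta$-term of (7).

We have also shown that, for $s=0$, maps of class $\mathrm{sp}(\beta)$ occur only at $a=0$. For $s\neq0$, Lemma 2(3) shows that they occur only at $a=a(s)$ and have class $\beta$. So the whole moduli space is proper over $V$, and the integral of $\psi^g\,\mathrm{ev}^*F$ over a slice $s=\text{const}$ is independent of $s$. For $s\ne0$ this integral is $I_{g,d}(t)$, by (T1) and Lemma 2(3). ∎

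**The cancellation.** Let $k$ be the greatest common divisor of all the $\mu_i$ and $\mu'_j$. The integer vector $(\mu,-\mu')/k$ is primitive, so its kernel in $E^\ell\times E^{\ell'}$ is a *connected* subgroup of $L_\eta$. This subgroup contains $(0,v)$ for every $v\in E[m/k]$.

Translation by an element of a connected subgroup acts trivially on homology. Thus the $\eta$-term of (7), as a function of $t$, is invariant under $E[m/k]$. By $(*)$, it contributes nothing to $\widehat I_{g,d}$ unless $k=m$, that is, unless
$$\mu=\mu'=(m).$$

In that case each of the three parts of the curve is connected, and $K_\eta=E[m]^2$ is finite. The complex dimension of $A_\eta$ is the sum of the genera of the two outer parts. So $A_\eta=0$ unless both have genus zero. The middle part then has genus $g$, and $B_\eta$ is a one-dimensional cycle
$$B_\eta=\sum_{v\in E[m]}B_{g,e}(v)\,\big[\{\xi'=\xi+v\}\big].$$

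The $\eta$-term of (7) is now $m^2\sum_{\xi,\xi'}A_\eta(\xi,\xi')\,B_{g,e}(\xi'+t-\xi)$. Its sum against $\chi$ is
$$\Big(m^2\sum_{\xi,\xi'}A_\eta(\xi,\xi')\,\chi(\xi-\xi')\Big)\,\widehat B_{g,e}.$$
The bracket depends only on $d_1$ and $d_2$. Let $Q(d-e)$ be its sum over $d_1+d_2=d-e$. We obtain
$$\widehat I_{g,d}=\sum_{e\ge0}Q(d-e)\,\widehat B_{g,e}\qquad(g=0,1),\tag{8}$$
with the same numbers $Q$ in both genera.

## 6. The middle component

**Lemma 4.** We have $\widehat B_{0,0}=1$. For $e\ge1$ we have $\widehat B_{0,e}=0$ and
$$\widehat B_{1,e}=\begin{cases}2m^2\,\sigma(e/m)&\text{if }m\mid e,\\0&\text{otherwise.}\end{cases}$$

*Proof.* We use rubber maps, that is, relative maps to $\mathbb P^1\times E$ modulo the scaling of $\mathbb P^1$. By rigidification [MP1, §1.5], the virtual class capped with $\mathrm{ev}^*F$ pushes forward to the virtual class of one-pointed rubber maps, compatibly with $\psi$. Let $P,P'$ be the two contact points on the domain.

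In genus zero the map to $E$ is constant, so $e=0$. For each value of the constant there is one pointed rubber map, namely $z\mapsto z^m$ marked at $z=1$. It has no automorphisms. Hence $B_{0,0}=\mathbf 1_{\{0\}}$.

Now let $g=1$ and $e\ge1$. The dilaton equation removes $\psi$ and the marked point, with a factor $2g-2+2=2$. It remains to count unmarked rubber maps. By translation we may require that $P$ maps to $0\in E$.

Since $e\ge1$, the domain has a smooth elliptic component $C$ covering $E$, and its dual graph is a tree. Any component that is nonconstant over $\mathbb P^1$ can be continued through zeros and poles to a chain from $P$ to $P'$. A tree contains only one such chain. So each level of the target has a single nonconstant component, totally ramified at both ends.

A level not containing $C$ would be unstable, so there is only one level. The domain is therefore either $C$ itself, or $C$ with one rational tail carrying both $P$ and $P'$.

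Consequently a rubber map is a point of $\overline M_{1,2}(E,e)$ together with a trivialization of $\mathcal O(mP-mP')$ up to scale. The same description holds in families.

The locus in $\overline M_{1,2}(E,e)$ where $P$ maps to $0$ is the disjoint union of the curves $C=\mathbb C/\Lambda'$, over the sublattices $\Lambda'\subset\Lambda$ of index $e$. The coordinate on $C$ is $w=P'-P$, and $w=0$ is the curve with a rational tail. The bundle $\mathcal O(mP-mP')$ is pulled back from $C$, and it is trivial exactly on the subscheme $\{mw=0\}=C[m]$.

This subscheme is reduced and of the expected dimension, and the maps have no automorphisms. So each of its points counts once:
$$\widehat B_{1,e}=2\sum_{[\Lambda:\Lambda']=e}\ \ \sum_{w\in\frac1m\Lambda'/\Lambda'}\chi(w\bmod\Lambda).$$

The inner sum is $m^2$ if $\Lambda'$ lies in $\Lambda_\chi=\{\nu\in\Lambda:\chi(\nu/m)=1\}$, and it is zero otherwise. The lattice $\Lambda_\chi$ has index $m$ in $\Lambda$. Since a lattice of rank two has $\sigma(j)$ sublattices of index $j$, the lemma follows. ∎

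## 7. End of the proof

For $g=0$, equation (8) and Lemma 4 give $Q(d)=\widehat I_{0,d}$. For $g=1$, writing $\kappa=\widehat B_{1,0}$, they give
$$\widehat I_{1,d}=\kappa\,\widehat I_{0,d}+2m^2\sum_{j\ge1}\sigma(j)\,\widehat I_{0,\,d-mj}.$$
Put $d=m(n+1)$, substitute (6), and divide by $m$:
$$\frac{m^2n}{12}\,D_m(n)=\kappa\,D_m(n)+2m^2\sum_{j\ge1}\sigma(j)\,D_m(n-j).$$
At $n=-1$ the sum vanishes and $D_m(-1)\ne0$, by (4). Hence $\kappa=-m^2/12$, and the equation becomes (5). Therefore $D_m=m^{-3}G$ for every $m$, which proves the Theorem. ∎

For the Corollary, write $A^2=8n$. By (3),
$$GW^{\mathcal H}_{A,0}-GW^{\mathcal H}_{B,0}=N(2,n)-N(1,4n)=D_2(n)=\tfrac18D_1(n)=\tfrac18\,GW^{\mathcal H}_{A/2,0}.\qquad∎$$
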